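\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\mult}{\mathrm{mult}}
\newcommand{\nega}{\mathrm{neg}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\SW}{\mathcal{S}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}

\begin{document}

\title[Largest multiplicities of Schubert varieties]
{The largest multiplicity of a singularity in a Schubert variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the largest Hilbert--Samuel multiplicity of a $d$-dimensional
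Schubert singularity is $\exp(\Theta(d\log\log d))$. The upper bound holds at
every point of every Schubert variety, in all finite types and all
characteristics, and does not involve the rank of the group. It also bounds the
values of Kazhdan--Lusztig polynomials and the sizes of Bruhat intervals. The
lower bound is reached in type A, where vexillary Schubert varieties never have
multiplicity above $2^d$.

For the upper bound we count reduced subwords of a word built by merge sort. For
the lower bound we count hives in the coordinate ring of a variety of matrices
with nested rank conditions.
\end{abstract}

\maketitle

\section{Introduction}

In qualitative terms, the singularities of Schubert varieties are well
understood: they are normal and Cohen--Macaulay, and they can be located
combinatorially \cite{BL}. Their numerical invariants are much harder to control.
The most basic of these is the {\it Hilbert--Samuel multiplicity}, for which a
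general rule has long been sought; see the survey \cite{WY}.

Let $w\leq v$ be elements of a Weyl group, so that the fixed point $p_v$ lies on
the Schubert variety $\Omega_w$. Up to a smooth factor, the singularity at $p_v$
is that of a slice of dimension $d=\ell(v)-\ell(w)$. The same slice reappears in
flag varieties of arbitrarily large rank, so $d$ is the natural measure of its
size. Even without a rule, one would like to do the following:
\begin{quotation}
{\it Determine how large $\mult_{p_v}\Omega_w$ can be, in terms of $d$.}
\end{quotation}
In this article we do so, up to a constant factor in the logarithm, with no
restriction on $w$, $v$, the type, or the characteristic.

Exact formulas are known for special classes. For Grassmannians there are
recursions, determinants, and counts of lattice paths or excited Young diagrams
\cite{LW,RZ,Kra,IN}. Li and Yong \cite{LY} treated vexillary permutations in
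type A. Anderson, Ikeda, Jeon and Kawago \cite{AIJK}, whose paper is our starting
point, showed in all classical types that a vexillary singularity is a
Grassmannian one up to a smooth factor. Graham and Kreiman \cite{GK} handled
cominuscule points, where the torus acts on the slice by dilations.

For vexillary $w$ in type A, the multiplicity is the number of excited Young
diagrams of a skew shape with at most $d$ boxes \cite[Theorems 4.1 and 7.1]{AIJK}.
By a lemma of Morales, Pak and Panova \cite[\S4]{MPP}, it is therefore at most
$2^d$. Much less was known for arbitrary $w$. Woo \cite{Wo} computed the largest
multiplicity on each Schubert variety for $S_5$ and $S_6$. Huneke and Watanabe
\cite{HW} bound the multiplicity of a rational singularity of embedding dimension
$e$ by $\binom{e-1}{d-1}$. Since $e$ can be quadratic in $d$, this gives nothing
better than $\exp(O(d\log d))$.

It turns out that the growth is faster than exponential, but only slightly. Here
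are the varieties which show this. Consider matrices with $4^H$ rows and $2^H$
columns. Divide the rows into consecutive groups of $4$, of $16$, of $64$, and so
on, and require that each group of $4^s$ rows have rank at most $2^s$. These
matrices form a slice of a type A Schubert variety. Its dimension is at most
$D=(H+1)4^H$, and we will see that its multiplicity is at least
$((H+1)/1024)^D$.

\begin{thm*}
There are absolute constants $c,C>0$ with the following property. For $d\geq2$,
let $M(d)$ be the supremum of $\mult_{p_v}\Omega_w$ over all flag varieties
of finite type and all $w\leq v$ with $\ell(v)-\ell(w)=d$. Then, in every
characteristic,
\[
 (c\log d)^{d}\;\leq\; M(d)\;\leq\;(C\log d)^{8d}.
\]
The lower bound holds within each classical type. In type A the exponent $8d$ can
be replaced by $2d$.
\end{thm*}

\noindent
Thus $\log M(d)$ has order exactly $d\log\log d$.

The upper bound starts from Knutson's degeneration \cite{Kn}. It shows that the
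multiplicity is at most the number of reduced subwords for $w$ in any reduced word
$Q$ for $v$. These subwords, the complements of the facets of a subword complex
\cite{KM}, generalize excited Young diagrams. Our contribution is to choose $Q$
well and count them. We cut the wiring diagram of $Q$ in half repeatedly, and
record only the data needed to cross each cut. There are $O(\log d)$ rounds of
cutting, but only $O(d)$ items are recorded in all rounds together. Each item
costs a bounded power of the number of rounds, and this is the source of the
double logarithm. The counting takes place in type A, and the other classical
types are reduced to it.

The same count controls other invariants. Dyer \cite{Dy} proved that finite
Coxeter groups contain only finitely many Bruhat intervals of length $d$, up to
isomorphism. For Weyl groups, we find that such an interval has at most
$\exp(O(d\log\log d))$ elements, and that the same bound holds for the
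Kazhdan--Lusztig value $P_{w,v}(1)$ (Corollary~\ref{c.KL}).

\section{Notation and Definitions}

The ground field is algebraically closed, of any characteristic. We take a
semisimple group $G$ with opposite Borel subgroups $B$ and $B_-$, and write $W$
for the Weyl group and $p_w=wB\in G/B$. Set
\[
 \Omega_w=\overline{B_-\cdot p_w},\qquad X_v^\circ=B\cdot p_v .
\]
For $w\leq v$, the scheme $\Omega_w\cap X_v^\circ$ is called a {\it
Kazhdan--Lusztig variety}. Its product with an affine space is a neighborhood of
$p_v$ in $\Omega_w$ \cite[Lemma A.4]{KL}. It is therefore reduced, irreducible,
normal and Cohen--Macaulay \cite{BK}, of dimension $d=\ell(v)-\ell(w)$. If $v$
lies in a standard parabolic subgroup of $W$, this variety can be computed in the
corresponding Levi subgroup. In particular, products of Kazhdan--Lusztig
varieties of type A are again such varieties, and they occur in every classical
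type.

Let $Q$ be a reduced word for $v$. A {\it subword} is a set of positions in $Q$.
Let $\EE_Q(w)$ be the set of subwords which are reduced words for $w$. Let
$\SW_Q(w)$ be the set of all subwords, reduced or not, whose product is $\geq w$.
Each member of $\SW_Q(w)$ contains a member of $\EE_Q(w)$, and the latter omits
exactly $d$ letters. Hence
\begin{equation}\label{e.allsub}
 \#\SW_Q(w)\leq 2^d\,\#\EE_Q(w).
\end{equation}
Exchanging adjacent commuting letters of $Q$ does not change these numbers. Our
reference for Bruhat order is \cite{BB}.

\subsection*{Type A}
Here $W=S_n$, generated by $s_i=(i,i+1)$, and $B$ consists of upper triangular
matrices. Put
\[
 r_w(q,p)=\#\{i\leq p \mid w(i)\leq q\}.
\]
This is the rank of the northwest $q\times p$ submatrix of any matrix
representing a point of $B_-\cdot p_w$. We have $w\leq v$ if and only if
$r_w\geq r_v$.

The wiring diagram of $Q$ is read from right to left, so that {\it wire $i$}
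starts at level $i$ and ends at level $v(i)$. A subword is drawn by replacing each
omitted crossing by an {\it elbow}, where the two strands touch without crossing.
The strands of the new picture are called {\it pipes}. The subword is reduced
exactly when no two pipes cross twice.

\subsection*{Types C and B}
Here $W$ is the group of permutations of $\{-n,\ldots,-1,1,\ldots,n\}$ which
commute with negation. We regard it as a subgroup of $S_{2n}$. Its generators are
$s_0=(-1,1)$ and $s_i=(i,i+1)(-i,-i-1)$ for $1\leq i<n$. Let $\nega(w)$ be the
number of $i>0$ with $w(i)<0$. The length of $w$ in $S_{2n}$ is
\begin{equation}\label{e.lenC}
 \ell_A(w)=2\ell(w)-\nega(w).
\end{equation}

\subsection*{Type D}
Now $W$ is the subgroup on which $\nega$ is even. It is generated by
$s_0'=s_0s_1s_0$ and $s_1,\ldots,s_{n-1}$, and
\begin{equation}\label{e.lenD}
 \ell_A(w)=2\ell(w)+\nega(w).
\end{equation}

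\section{Active wires and balanced words}\label{s.balanced}

In this section $w<v$ are in $S_n$, and $d=\ell(v)-\ell(w)$. We construct the
word to be used in the upper bound. Since $n$ may be far larger than $d$, we first
single out the wires which matter.

\subsection{Active wires}
Call an index $i$, and the wire $i$, {\it active} for $[w,v]$ if $u(i)\neq v(i)$
for some $u\in[w,v]$. The following lemma is close in spirit to Dyer's reduction
to a reflection subgroup \cite{Dy}.

\begin{lemma}\label{l.active}
\leavevmode
\begin{enumerate}
\item At most $2d$ indices are active.
\item Let $Q$ be any reduced word for $v$. Every letter omitted by a member of
$\EE_Q(w)$ is a crossing of two active wires.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Fix a maximal chain from $w$ to $v$. Each of its $d$ steps exchanges two
positions. We show that an index $i$ which is never exchanged is inactive.

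A step exchanging positions $j<j'$, which carry the values $y<y'$ in some order,
changes $r(q,p)$ only when $y\leq q<y'$ and $j\leq p<j'$. Since the step is a
cover, we cannot have both $j<i<j'$ and $y<v(i)<y'$. So $r_w$ and $r_v$ agree at
the four points of $\{v(i)-1,v(i)\}\times\{i-1,i\}$. For $u\in[w,v]$ the function
$r_u$ takes the same four values, and these force $u(i)=v(i)$.

(2) Write $Q=Q's$ and $v'=vs$, and let $i$ be inactive. We show by induction on
the length of $Q$ that no omitted letter lies on wire $i$. This wire continues as
wire $s(i)$ of $Q'$. Observe that if $w\leq v'$, then $v'(i)=v(i)$, so $s(i)=i$.

Suppose the last letter is omitted. Then $w\leq v'$, so this letter is not on wire
$i$. Also $i$ is inactive for $[w,v']$, and induction applies.

Suppose the last letter is kept, so $ws<w$. It is enough to see that $s(i)$ is
inactive for $[ws,v']$. For $u$ in this interval, the larger of $u$ and $us$ lies
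in $[w,v]$, by the lifting property. If it is $us$, then
$u(s(i))=v(i)=v'(s(i))$. If it is $u$, then $w\leq v'$, so $s(i)=i$ and the same
equalities hold.
\end{proof}

\subsection{Balanced words}
For an interval $J\subseteq\{1,\ldots,n\}$, let $v_J$ be the permutation of $J$
whose values have the same relative order as the values of $v$ on $J$. If $J$ is
cut into two intervals $J'$ and $J''$, there is a length-additive factorization
\[
 v_J=m_J\,v_{J'}\,v_{J''},
\]
where $m_J$ is increasing on $J'$ and on $J''$.

Let $t_J$ be the number of active indices in $J$. We define a reduced word $Q_J$
for $v_J$ recursively, as in merge sort. If $t_J\leq1$, take any reduced word.
Otherwise cut $J$ so that $|t_{J'}-t_{J''}|\leq1$, choose a reduced word $M_J$ for
$m_J$, and put $Q_J=M_JQ_{J'}Q_{J''}$. A word obtained in this way, up to
commutations, will be called {\it balanced}. The $M_J$ are its {\it blocks}.

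Put $L=\lceil\log_2 2d\rceil$. By Lemma~\ref{l.active}, a balanced word $Q$ for
$v$ has the following properties.
\begin{enumerate}
\item[(B1)] There are fewer than $2d$ blocks. The block $M_J$ involves only the
wires $i\in J$.
\item[(B2)] Each $t_J$ is at most $2^L$, and each index lies in at most $L$ of the
intervals which are cut. So the sum of the $t_J$ over all blocks is at most $2dL$.
\item[(B3)] A member of $\EE_Q(w)$ omits letters only inside blocks, and only at
crossings of active wires.
\end{enumerate}

In the block $M_J$, the wires entering at the levels $J'$ do not cross each other,
and neither do those entering at the levels $J''$. Drawing the first family
horizontally and the second vertically makes the crossings into the boxes of a
Young diagram. This is the usual picture of a Grassmannian permutation
\cite[\S19]{Po}.

\section{The multiplicity bounds}

Let $\mathfrak m$ be the maximal ideal of a point $p$ on a scheme $X$ of dimension
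$\delta$ at $p$. The multiplicity $\mult_pX$ is defined by the asymptotic formula
$\dim\mathcal O_{X,p}/\mathfrak m^k\sim(\mult_pX)\,k^\delta/\delta!$. We need three
standard facts.
\begin{enumerate}
\item[(M1)] Multiplicity is multiplicative on products, and equals $1$ at a smooth
point. So $\mult_{p_v}\Omega_w=\mult_{p_v}(\Omega_w\cap X_v^\circ)$.
\item[(M2)] It is upper semicontinuous along a section of a flat family. It is
additive over top-dimensional components, counted with their lengths.
\item[(M3)] If $X$ is a Cohen--Macaulay cone with graded coordinate ring $R$, then
$\dim R_k\leq\binom{k+\delta-1}{\delta-1}\mult_0X$.
\end{enumerate}

Here is the main theorem with explicit constants, which we have not tried to
optimize.

\begin{theorem}\label{t.main}
Let $d\geq1$ and $L=\lceil\log_2 2d\rceil$.
\begin{enumerate}
\item Let $w<v$ be elements of any Weyl group, with $\ell(v)-\ell(w)=d$. There is a
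reduced word $Q$ for $v$ such that
\[
 \mult_{p_v}\Omega_w\;\leq\;\#\EE_Q(w)\;\leq\;(3000L)^{8d}.
\]
In type A, the right side can be replaced by $(500L)^{2d}$.
\item In each classical type there are $w<v$ with $\ell(v)-\ell(w)=d$ and
\[
 \mult_{p_v}\Omega_w\;\geq\;(2^{-14}L)^d .
\]
\end{enumerate}
\end{theorem}

\begin{example}
For $w=1\,3\,2\,4$ and $v=3\,4\,1\,2$, the Kazhdan--Lusztig variety is the cone of
singular $2\times2$ matrices. Its multiplicity is $2$, and $w=s_2$ occurs twice in
$Q=s_2s_1s_3s_2$. More generally, the $a\times b$ matrices of rank at most one
form a Kazhdan--Lusztig variety with $d=a+b-1$ and multiplicity
$\binom{d-1}{a-1}$. So the bound $2^d$ for vexillary singularities is nearly
attained.
\end{example}

\begin{example}
The choice of word matters. For $w=s_1$ and $v=3\,2\,1$ the multiplicity is $1$.
The word $s_2s_1s_2$ gives this value, while $s_1s_2s_1$ gives the bound $2$.
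\end{example}

\begin{corollary}\label{c.KL}
In the situation of Theorem~\ref{t.main}(1), both the Kazhdan--Lusztig value
$P_{w,v}(1)$ and the cardinality of $[w,v]$ are at most $2^d(3000L)^{8d}$. In type
A they are at most $2^d(500L)^{2d}$.
\end{corollary}

\begin{proof}
By \eqref{e.allsub}, it suffices to bound both numbers by $\#\SW_Q(w)$. Every
element of $[w,v]$ is the product of a member of $\SW_Q(w)$, which settles the
second. For the first we use an observation of Deodhar \cite{De}. In the group
ring, put $C_u=\sum_xP_{x,u}(1)\,x$. By the positivity properties of the
Kazhdan--Lusztig basis, the product of $1+s$ over the letters of $Q$ is $C_v$ plus
a nonnegative combination of other $C_u$, and each $C_u$ has nonnegative
coefficients. So $P_{w,v}(1)$ is at most the number of subwords with product $w$.
\end{proof}

Products of quadric cones and lines show that both quantities can be exponential
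in $d$. So in the corollary, at most the factor $\log\log d$ can be removed from
the exponent.

The proof of Theorem~\ref{t.main} is arranged as follows. The first inequality in
(1) is proved in \S\ref{s.degen}. The main estimate, for a single block of a
balanced word, is Proposition~\ref{p.block}. In \S\ref{s.count} we multiply these
estimates over the blocks, and then pass to the other types. Part (2) is
independent of all this, and is proved in \S\ref{s.lower}.

\section{A degeneration}\label{s.degen}

Over $\CC$, the next lemma is immediate from Knutson's theorem that
$\Omega_w\cap X_v^\circ$ degenerates to a reduced union of coordinate subspaces
indexed by $\EE_Q(w)$ \cite{Kn}. We run his degeneration at the level of cycles, to
make clear that the characteristic plays no role.

\begin{lemma}\label{l.degen}
For every reduced word $Q$ for $v$, we have $\mult_{p_v}\Omega_w\leq\#\EE_Q(w)$.
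\end{lemma}

\begin{proof}
Let $Q=s_{i_1}\cdots s_{i_l}$, and let $x_i\colon\Aff^1\to B$ be the simple root
subgroups. The map
\[
 \phi_Q(t_1,\ldots,t_l)=x_{i_1}(t_1)\dot s_{i_1}\cdots x_{i_l}(t_l)\dot s_{i_l}B
\]
is an isomorphism $\Aff^l\to X_v^\circ$ taking $0$ to $p_v$. Put
$Z_Q(w)=\phi_Q^{-1}(\Omega_w)$. We use induction on $l$, giving the empty variety
multiplicity $0$. We may assume $w\leq v$ and $l>0$.

Write $Q=Q's$, and let $P_s$ be the minimal parabolic subgroup attached to $s$.
For fixed $y\in\Aff^{l-1}$, the point $\phi_Q(y,t)$ moves along a fiber of
$G/B\to G/P_s$. The map $\phi_Q$ extends to $\Aff^{l-1}\times\mathbb P^1$, with
$\phi_Q(y,\infty)=\phi_{Q'}(y)$.

If $ws>w$, then $\Omega_w$ is a union of fibers, so
$Z_Q(w)=Z_{Q'}(w)\times\Aff^1$. In this case $\#\EE_Q(w)=\#\EE_{Q'}(w)$.

If $ws<w$, then $\Omega_{ws}$ is a union of fibers, and the cell $B_-\cdot p_w$
maps isomorphically onto the image of $B_-\cdot p_{ws}$ in $G/P_s$. So $Z_Q(w)$ is
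the closure of the graph of a rational function $f$ on the normal variety
$Y=Z_{Q'}(ws)$. Near a general point of a pole of $f$, the subscheme $\{1/f=0\}$ is
contained in $Z_{Q'}(w)$, which is empty or a reduced prime divisor. So the polar
divisor of $f$ is at most $Z_{Q'}(w)$.

Now let $\varepsilon\to0$ in the closure of the graph of $\varepsilon f$. The
origin lies in every member of this flat family. At the generic point of a prime
divisor of $Y$, write $f=a/b$ with $a$ or $b$ a unit. There the family is
$bt=\varepsilon a$, with special fiber $bt=0$. So the cycle of the special fiber
is at most
\[
 [Z_{Q'}(ws)\times\{0\}]+[Z_{Q'}(w)\times\Aff^1].
\]
Since $\#\EE_Q(w)=\#\EE_{Q'}(ws)+\#\EE_{Q'}(w)$, the lemma follows from (M1) and
(M2).
\end{proof}

\section{Pipe dreams in a Young diagram}\label{s.pipe}

Draw a Young diagram $\lambda$ with its longest row at the bottom. Each row is a
wire running east, and each column is a wire running north. In this section we
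number the wires $1,2,\ldots$ in the order in which they leave the diagram, from
northwest to southeast. Thus columns increase from left to right, rows increase
from top to bottom, and a column $c$ meets a row $r$ exactly when $c<r$. The
letters $c,c'$ always denote columns, and $r,r'$ rows.

A {\it pipe dream} puts a cross or an elbow in each box. An elbow joins west to
north and south to east. The pipe dream is {\it reduced} if no two pipes cross
twice. We name each pipe after the wire $x$ on which it enters, and write
$\sigma(x)$ for the wire on which it leaves. Pipes travel north and east, so
\[
 \sigma(r)\leq r,\qquad \sigma(c)\geq c .
\]
A pipe never returns to a wire it has left. Hence the permutation $\sigma$ moves a
wire if and only if that wire contains an elbow.

\subsection{The permutation}
We begin with a form of the relation between crossings, alignments and dimensions
of positroid cells \cite{Po,Wi,Co}.

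\begin{lemma}\label{l.identity}
The number of elbows in a reduced pipe dream with permutation $\sigma$ is
\[
 k=\#\{(c',c)\mid c'\leq c<\sigma(c')\leq\sigma(c)\}
  +\#\{(r',r)\mid \sigma(r')<\sigma(r)\leq r'<r\}.
\]
\end{lemma}

\begin{proof}
Along the southwest boundary, the rows enter in increasing order, followed by the
columns in increasing order. So the number of crosses is
\[
 I_R+I_C+\#\{(c,r)\mid\sigma(c)<\sigma(r)\},
\]
where $I_R$ and $I_C$ count the inversions of $\sigma$ among the rows and among the
columns. If there are $a$ rows, the last term is $\sum_r(\sigma(r)-1)-\binom a2$.
Likewise $|\lambda|=\sum_r(r-1)-\binom a2$. Therefore
\[
 k+I_R+I_C=\sum_r\bigl(r-\sigma(r)\bigr)=\#\{(x,r)\mid\sigma(r)\leq x<r\}.
\]

The pairs in which $x=r'$ is a row are the $I_R$ inversions together with the
second set in the lemma. Now let $x=c$ be a column. As many pipes move from above
$c$ to at most $c$ as move the other way, so
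\[
 \#\{r\mid\sigma(r)\leq c<r\}=\#\{c'\mid c'\leq c<\sigma(c')\}.
\]
As $c$ varies, the pairs $(c',c)$ on the right are the $I_C$ inversions together
with the first set in the lemma.
\end{proof}

\begin{lemma}\label{l.perms}
Fix a set $A$ of wires. The reduced pipe dreams with $k$ elbows which move exactly
the wires in $A$ have at most $32^k$ different permutations.
\end{lemma}

\begin{proof}
We may assume $|A|\leq2k$. Record the subset $A'\subseteq A$ consisting of the
images of the columns in $A$. For the columns $c$ and rows $r'$ in $A$, record also
\[
 f(c)=\#\{c'\mid c'\leq c<\sigma(c')\leq\sigma(c)\},\qquad
 f(r')=\#\{r\mid\sigma(r')<\sigma(r)\leq r'<r\}.
\]
These numbers sum to $k$ by Lemma~\ref{l.identity}. So there are at most
$2^{|A|}2^{k+|A|}\leq32^k$ records.

The record determines $\sigma$. Taking the columns of $A$ in decreasing order,
$\sigma(c)$ is the $f(c)$-th smallest among the unused elements of $A'$ which
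exceed $c$. Taking the rows of $A$ in increasing order, $\sigma(r')$ is the
$(f(r')+1)$-th largest among the unused elements of $A\smallsetminus A'$ which are
at most $r'$.
\end{proof}

\subsection{Cutting a pipe dream}
Cut $\lambda$ along a horizontal line between two rows. Both parts are Young
diagrams, and our numbering induces the correct order on the wires of each. A
reduced pipe dream restricts to reduced pipe dreams in the lower and upper parts.
Let $\sigma_1$ and $\sigma_2$ be their permutations, extended by the identity to all
wires, so that $\sigma=\sigma_2\sigma_1$. Call a column {\it shared} if it has elbows
in both parts.

\begin{lemma}\label{l.cut}
Fix the cut and the permutation $\sigma$, and let $k$ be the number of elbows. The
reduced pipe dreams with permutation $\sigma$ and exactly $m$ shared columns give
at most $2^m\binom{2k}{m}^2$ different permutations $\sigma_1$.
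\end{lemma}

\begin{proof}
Call a column {\it tall} if it crosses the cut. Call a pipe a {\it through pipe}
if it crosses the cut. The pipe $x$ is a through pipe exactly when $x$ is a column
or a lower row, and $\sigma(x)$ is a tall column or an upper row. So the set of
through pipes is known from $\sigma$. For any other pipe, $\sigma_1(x)=x$ if $x$ is
an upper row, and $\sigma_1(x)=\sigma(x)$ if not. It remains to specify the
bijection $\sigma_1$ from through pipes to tall columns.

Record the set of shared columns. For each shared column $c$, let
$x=\sigma_1^{-1}(c)$. Record whether $x$ is a row or a column, and record a number
$g(c)$ defined as follows.
\begin{itemize}
\item If $x$ is a column, then $g(c)$ counts the through pipes $y$ which are
columns and satisfy $x<y<c<\sigma_1(y)$.
\item If $x$ is a row, then $g(c)$ counts the through pipes $y$ which are rows and
satisfy $x<y$ and $c<\sigma_1(y)$.
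\end{itemize}
In the second case $\sigma_1(y)<x$, because a tall column meets every lower row. So
in both cases $(x,y)$ is one of the pairs counted by Lemma~\ref{l.identity} for the
lower part. Hence $\sum g(c)\leq k$. The shared columns are among the at most $k$
columns moved by $\sigma$. So the number of records is at most
\[
 \binom km\,2^m\binom{k+m}{m}\leq2^m\binom{2k}m^2 .
\]

We recover $x=\sigma_1^{-1}(c)$ from the record, taking the tall columns $c$ from
left to right. Say that a through pipe is {\it available} if it has not been
assigned to an earlier tall column.

Suppose $c$ is shared. If $x$ is a row, it is the $(g(c)+1)$-th largest available
row. If $x$ is a column, then $x<c$ because $\sigma_1$ moves $c$. So $x$ is the
$(g(c)+1)$-th largest of the available columns smaller than $c$.

Suppose $c$ is not shared, and put $z=\sigma^{-1}(c)$. If $c$ has no elbow in the
upper part, then $x=z$, and $z$ is available. Otherwise $c$ has no elbow in the
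lower part, so $x=c$. In this case $z$ is not available, since it either enters on
an upper row or crosses the cut to the left of $c$. So $x=z$ if $z$ is available,
and $x=c$ if not.
\end{proof}

If we keep cutting until every piece has one moved row, then two consecutive
elbows in a column are separated exactly once. So the total number of shared
columns is less than $k$, however many rounds of cutting there are. This is the
reason for the following estimate.

\begin{proposition}\label{p.block}
Let $L\geq1$ be an integer, and let $A$ be a set of at most $2^L$ wires. The number
of reduced pipe dreams in $\lambda$ which have $k$ elbows and move exactly the wires
in $A$ is at most
\[
 (64e^4L^2)^k\,L^{-|A|}.
\]
\end{proposition}

\begin{proof}
Let $\sigma$ be the permutation of a reduced pipe dream with $k$ elbows, in any
Young diagram. Suppose it moves exactly $b$ columns and at most $2^h$ rows. We
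claim that the number $N(\sigma)$ of reduced pipe dreams with this permutation
satisfies
\begin{equation}\label{e.claim}
 N(\sigma)\leq(1+1/L)^{4kh}\,(2L^2)^{k-b}.
\end{equation}

If at most one row is moved, the elbows are the intersections of that row with the
moved columns. Then $k=b$ and $N(\sigma)=1$. Otherwise, cut so that each part
contains at most $2^{h-1}$ of the moved rows, and use induction on $h$. Suppose the
two parts have $k_1,k_2$ elbows and move $b_1,b_2$ columns, and that $m$ columns are
shared. Then $k_1+k_2=k$ and $b_1+b_2=b+m$, so
\[
 N(\sigma_1)N(\sigma_2)\leq(1+1/L)^{4k(h-1)}(2L^2)^{k-b-m}.
\]
We sum over $\sigma_1$ using Lemma~\ref{l.cut}. This gives \eqref{e.claim}, because
\[
 \sum_m2^m\binom{2k}m^2(2L^2)^{-m}
 \leq\Bigl(\sum_m\binom{2k}mL^{-m}\Bigr)^2=(1+1/L)^{4k}.
\]

After reflecting $\lambda$ in its diagonal if necessary, at least half of the wires
in $A$ are columns, so $2b\geq|A|$. With $h=L$, the claim gives
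$N(\sigma)\leq(2e^4L^2)^kL^{-|A|}$. By Lemma~\ref{l.perms} there are at most $32^k$
choices of $\sigma$.
\end{proof}

\section{Counting reduced subwords}\label{s.count}

We now bound $\#\EE_Q(w)$. Together with Lemma~\ref{l.degen}, this proves
Theorem~\ref{t.main}(1).

\subsection{Type A}

\begin{theorem}\label{t.typeA}
Let $w<v$ be in $S_n$, with $d=\ell(v)-\ell(w)$ and $L=\lceil\log_22d\rceil$. For
every balanced word $Q$ for $v$, we have $\#\EE_Q(w)\leq(500L)^{2d}$.
\end{theorem}

\begin{proof}
A member of $\EE_Q(w)$ restricts to a reduced pipe dream in the Young diagram of
each block $M_J$. By (B3) it is determined by these restrictions. Suppose the one in
$M_J$ has $k_J$ elbows and moves the set of wires $A_J$. Then $\sum k_J=d$, and $A_J$
is a subset of the $t_J$ active wires in $J$.

By (B1) there are at most $2^{3d}$ choices for the numbers $k_J$. For each choice,
Proposition~\ref{p.block} and (B2) bound the number of subwords by
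\[
 \prod_J\sum_{A_J}(64e^4L^2)^{k_J}L^{-|A_J|}
 =(64e^4L^2)^d\prod_J(1+1/L)^{t_J}\leq(64e^6L^2)^d .
\]
Finally, $512e^6<500^2$.
\end{proof}

\subsection{Type C}
Write $v=m\,v_+$, where $v_+$ permutes $\{1,\ldots,n\}$ and $m(1)<\cdots<m(n)$. This
factorization is length-additive, both in $W$ and in $S_{2n}$. Let $Q=MQ_+$, where
$M$ and $Q_+$ are reduced words for the two factors. We {\it unfold} $Q$ to a word
$\tilde Q$ in $S_{2n}$, by writing each $s_i$ with $i>0$ as a product of two simple
transpositions.

The letter $s_0$ occurs $\nega(v)$ times in $Q$, so $\tilde Q$ is reduced by
\eqref{e.lenC}. Unfolding embeds $\EE_Q(w)$ in $\SW_{\tilde Q}(w)$, and in particular
$w<v$ in $S_{2n}$. Put $\tilde d=\ell_A(v)-\ell_A(w)$. Multiplying by a reflection
changes $\nega$ by at most $2$, so
\[
 \tilde d\leq2d+|\nega(v)-\nega(w)|\leq4d .
\]

Conjugation by $i\mapsto-i$ is an automorphism of the Bruhat order of $S_{2n}$
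which fixes $w$ and $v$. So the set of active indices for the interval $[w,v]$ of
$S_{2n}$ is symmetric, and we may make the first cut between $-1$ and $1$. Choose
$Q_+$ to be a balanced word $Q_J$ for $J=\{1,\ldots,n\}$. Up to commutations,
$\tilde Q$ consists of a reduced word for $m$, then the mirror image of $Q_+$, then
$Q_+$. So $\tilde Q$ is balanced. By \eqref{e.allsub} and Theorem~\ref{t.typeA},
\[
 \#\EE_Q(w)\leq2^{\tilde d}\,\#\EE_{\tilde Q}(w)
 \leq2^{4d}\bigl(500(L+2)\bigr)^{8d}\leq(3000L)^{8d}.
\]

\subsection{Type D}
We use the same factorization $v=m\,v_+$. For $M$ we take the word read from the
shifted Young diagram of $m$ (see \cite{IN}). This diagram has $\nega(v)$ or
$\nega(v)-1$ diagonal boxes. They carry $s_0'$ and $s_1$ alternately, beginning
with $s_0'$, so $s_0'$ occurs exactly $\nega(v)/2$ times.

Unfold $s_0'=s_0s_1s_0$ into four simple transpositions, and the other letters into
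two. Then $\tilde Q$ has $2\ell(v)+\nega(v)$ letters, so it is reduced by
\eqref{e.lenD}. An unfolded member of $\EE_Q(w)$ need not be reduced, but its product
is $w$, so it lies in $\SW_{\tilde Q}(w)$. The rest of the type C argument applies
unchanged.

\subsection{Type B and the remaining types}
The number $\#\EE_Q(w)$ depends only on the Coxeter group, so type B is covered by
type C. In an irreducible exceptional group a reduced word has at most $120$
letters, so $\#\EE_Q(w)\leq120^d$. If $W$ is reducible, we concatenate words for its
factors. The numbers $d$ add and the counts multiply, and a factor with $d=0$
contributes $1$. This completes the proof of Theorem~\ref{t.main}(1).

\section{Nested rank conditions}\label{s.lower}

It remains to prove Theorem~\ref{t.main}(2), and it is enough to do so in type A.
The Kazhdan--Lusztig varieties of a given pair over all fields come from one flat
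scheme over $\mathbb Z$ \cite[II.14]{Ja}. By (M2), we may therefore work over $\CC$.

\subsection{The varieties}
Fix $H\geq1$, and put
\[
 N=2^H,\qquad n=4^H,\qquad D=(H+1)n .
\]
For $0\leq s\leq H$ we define a closed cone $Y_s$ of $4^s\times N$ matrices. Let
$Y_0$ be the space of all row vectors. Let $Y_{s+1}\subseteq Y_s^4$ consist of the
stacks of four matrices from $Y_s$ whose total rank is at most $2^{s+1}$. Then
$Y_H$ is the variety of the introduction. Such conditions on intervals of rows
also define the rank varieties of \cite{BC}.

\begin{lemma}\label{l.tower}
$Y_H$ is a Kazhdan--Lusztig variety of type A, of dimension at most $D$.
\end{lemma}

\begin{proof}
Given a matrix in $Y_H$, we can assign to each group of $4^s$ rows a
$2^s$-dimensional subspace of $\CC^N$ containing them, in such a way that smaller
groups get subspaces of those of the larger groups containing them. (Choose the
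subspaces in order of decreasing $s$.) These systems of subspaces form a tower of
Grassmann bundles, of dimension $\sum_{s<H}4^{H-s}\cdot2^s\cdot2^s=Hn$. Choosing
each row in its line presents $Y_H$ as the image of a vector bundle of rank $n$ on
the tower. So $Y_H$ is irreducible, of dimension at most $D$.

Let $v=(n+1,\ldots,n+N,1,\ldots,n)$ in one-line notation. The cell $X_v^\circ$
consists of the matrices
\[
 \begin{bmatrix}x&I_n\\ I_N&0\end{bmatrix},
\]
where $x$ is an arbitrary $n\times N$ matrix. For $0\leq p<q\leq n$, the rank of
the northwest $q\times(N+p)$ submatrix is $p$ plus the rank of rows $p+1,\ldots,q$
of $x$. So $Y_H$ is the intersection of $X_v^\circ$ with a closed $B_-$-stable set,
and hence is a union of varieties $\Omega_w\cap X_v^\circ$. Being irreducible, it is
one of them.
\end{proof}

The group $GL_N$ acts on $R_s=\CC[Y_s]$ by column operations. Write $V_\nu$ for the
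irreducible polynomial representation with highest weight $\nu$.

\begin{lemma}\label{l.tensor}
If $s<H$ and $\nu$ has at most $2^{s+1}$ parts, then $V_\nu$ has the same
multiplicity in $R_{s+1}$ as in $R_s^{\otimes4}$.
\end{lemma}

\begin{proof}
Restriction from $Y_s^4$ to $Y_{s+1}$ is surjective. We must show that it kills no
nonzero highest weight vector $F$ of weight $\nu$. Such an $F$ depends only on the
first $2^{s+1}$ columns. Take a point of $Y_s^4$ where $F\neq0$, and replace the other
columns by zero. The result is a point of $Y_{s+1}$ where $F\neq0$.
\end{proof}

\subsection{Hives}
We use the hive rule of Knutson and Tao \cite{KT} (see also \cite{PV}), in the
following form. For an integer function $f$ on the triangle $0\leq j\leq i\leq m$,
with $f(0,0)=0$, put
\[
 a(i,j)=f(i,j)-f(i-1,j),\qquad b(i,j)=f(i,j)-f(i,j-1).
\]
Let $\lambda,\mu,\nu$ be partitions with at most $m$ parts. The
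Littlewood--Richardson coefficient $c^\nu_{\lambda\mu}$ is the number of $f$ with
boundary values
\[
 a(i,0)=\lambda_i,\qquad b(m,j)=\mu_j,\qquad f(i,i)-f(i-1,i-1)=\nu_i,
\]
which satisfy
\begin{align}
 a(i,j-1)&\leq a(i,j) &&(1\leq j<i\leq m),\label{e.H1}\\
 a(i+1,j)&\leq a(i,j-1) &&(1\leq j\leq i<m),\label{e.H2}\\
 b(i+1,j+1)&\leq b(i,j) &&(1\leq j\leq i<m).\label{e.H3}
\end{align}

Let $\tau(m,K)$ be the partition with the $m$ parts $2H(K-2i+1)$, for
$1\leq i\leq m$.

\begin{lemma}\label{l.hives}
For $r\geq1$, put $\lambda=\tau(r,3r)$, $\kappa=\tau(2r,4r)$ and $\nu=\tau(2r,6r)$.
Then
\[
 c^\nu_{\kappa\kappa}\geq(H+1)^{(2r-1)(r-1)},\qquad
 c^\kappa_{\lambda\lambda}\geq(H+1)^{(r-1)^2}.
\]
\end{lemma}

\begin{proof}
Take $m=2r$, and consider $f_0=2H(\alpha i+\beta j-i^2+ij-j^2)$. For this function,
\[
 a(i,j)=2H(\alpha+j-2i+1),\qquad b(i,j)=2H(\beta+i-2j+1),
\]
and the differences along the diagonal are $2H(\alpha+\beta-2i+1)$. In each of
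\eqref{e.H1}--\eqref{e.H3}, the right side exceeds the left by $2H$. That difference
involves two values of $f$ with each sign. So the inequalities survive if we add
arbitrary integers between $0$ and $H$ to the values of $f_0$.

For the first bound, take $\alpha=4r$ and $\beta=2r$. The boundary values are
$\kappa,\kappa,\nu$, and we perturb at the $(2r-1)(r-1)$ interior points of the
triangle.

For the second, take $\alpha=3r$ and $\beta=r$, and use $f_0$ only on the
parallelogram
\[
 \Pi=\{(i,j)\mid0\leq j\leq r,\ j\leq i\leq j+r\}.
\]
Perturb at its $(r-1)^2$ interior points. Extend the result to the triangle by
setting $f(i,j)=f(j+r,j)$ for $i>j+r$, and $f(i,j)=f(i,r)$ for $j>r$. The sides of
$\Pi$ are unperturbed, so
\begin{align*}
 b(i,j)&=f_0(j+r,j)-f_0(j+r-1,j-1)=\lambda_j &&(j\leq r,\ i\geq j+r),\\
 a(i,j)&=f_0(i,r)-f_0(i-1,r)=\kappa_i &&(i>j\geq r).
\end{align*}
Also $b(i,j)=0$ for $j>r$, and $a(i,j)=0$ for $i>j+r$. It follows that the boundary
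values are $\lambda,\lambda,\kappa$.

We must check the inequalities which involve a point outside $\Pi$. There are three
cases.
\begin{itemize}
\item $j>r$. Then \eqref{e.H1} and \eqref{e.H3} are equalities, and \eqref{e.H2} says
$\kappa_{i+1}\leq\kappa_i$.
\item $j\leq r$ and $i\geq j+r$. Then \eqref{e.H2} says $0\leq0$, and \eqref{e.H3}
says $\lambda_{j+1}\leq\lambda_j$. Inequality \eqref{e.H1} says $0\leq0$ unless
$i=j+r$, when it follows from $a(j+r,j)\geq2H(r-j+1)-H>0$.
\item Inequality \eqref{e.H3} with $j=r$. Its left side is $0$, and
$b(i,r)\geq2H(i-r+1)-H>0$.
\end{itemize}
So every perturbation gives a hive.
\end{proof}

\subsection{The lower bound}

\begin{proposition}\label{p.lower}
We have $\mult_0Y_H\geq\bigl((H+1)/1024\bigr)^D$.
\end{proposition}

\begin{proof}
For $r=2^s$, let $m_s$ be the multiplicity of $V_{\tau(r,3r)}$ in $R_s$. Then $m_0=1$.
Group the four factors of $R_s^{\otimes4}$ in pairs. Lemmas~\ref{l.tensor} and
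\ref{l.hives} give
\[
 m_{s+1}\geq m_s^4\,(c^\kappa_{\lambda\lambda})^2\,c^\nu_{\kappa\kappa}
 \geq m_s^4\,(H+1)^{4r^2-7r}.
\]
Hence
\[
 \log_{H+1}m_H\geq\sum_{s<H}4^{H-1-s}(4\cdot4^s-7\cdot2^s)
 \geq n\bigl(H-\tfrac72\bigr)=D-\tfrac92n .
\]
Since $H+1\leq2^{H+1}$, we have $(H+1)^{9n/2}\leq2^{5D}$. So
$m_H\geq2^{-5D}(H+1)^D$.

These copies of $V_{\tau(N,3N)}$ lie in degree $k=|\tau(N,3N)|=4Hn\leq4D$. By
Lemma~\ref{l.tower}, the cone $Y_H$ is Cohen--Macaulay of dimension at most $D$. So
(M3) gives $m_H\leq\dim(R_H)_k\leq2^{5D}\,\mult_0Y_H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}(2)]
For $d<64$ the stated bound is less than $1$, so assume $d\geq64$. Take the largest
$H$ for which $D\leq\sqrt d$. Then $\sqrt d<(H+2)4^{H+1}\leq8^{H+1}$, so
\[
 H+1>\tfrac16\log_2d\geq\tfrac18L .
\]
Form the product of $\lfloor d/D\rfloor$ copies of $Y_H$ with enough affine lines to
make the dimension exactly $d$. This is a Kazhdan--Lusztig variety of type A. By (M1)
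and Proposition~\ref{p.lower}, its multiplicity is at least
$(H+1)^{d-\sqrt d}/1024^d$. Since $H+1\leq\sqrt d\leq2^{\sqrt d}$, this is at least
$((H+1)/2048)^d\geq(2^{-14}L)^d$.
\end{proof}

\begin{remark}
Theorem~\ref{t.main} does not determine the constant in front of $d\log\log d$. In
type A, it places the $d$-th root of the largest multiplicity between constant
multiples of $\log d$ and $(\log d)^2$. We do not know which power is correct. Nor do
we know whether the quantities in Corollary~\ref{c.KL} can grow faster than
exponentially in $d$.
\end{remark}

\end{document}
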